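\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}

\newcommand\bF{{\mathbb F}}
\newcommand\bG{{\mathbb G}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cB{{\mathcal B}}
\newcommand\cE{{\mathcal E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\fm{{\mathfrak m}}
\newcommand\oX{\overline{X}}
\newcommand\oE{\overline{\mathcal E}}
\newcommand\pl{\pi^{\rm loc}}
\newcommand\dlog{\operatorname{dlog}}
\newcommand\GL{{\rm GL}}
\newcommand\Hom{{\rm Hom}}
\newcommand\Lie{{\rm Lie}}
\newcommand\Mor{{\rm Mor}}

\numberwithin{equation}{section}

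\title[Fundamental group schemes over imperfect fields]
{On the fundamental group schemes of affine varieties over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an imperfect field of characteristic $p$. We show that a
pointed smooth affine $k$-variety is determined by Nori's fundamental
group scheme, and that every isomorphism of such group schemes comes
from a unique isomorphism of varieties. When $[k:k^p]>p$, or when $k$
is finitely generated, the fundamental group scheme is even a fully
faithful functor on these varieties. The ground field may be separably
closed, and no condition is imposed on the homomorphisms. As an
application, a smooth connected commutative affine algebraic group is
determined by the epimorphism from Nori's fundamental group to its
profinite fundamental group.
\end{abstract}

\maketitle

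\section{Introduction}
\label{sec:int}

Pointed homotopy classes of maps to an aspherical complex correspond
bijectively to homomorphisms of fundamental groups. Grothendieck's
anabelian conjectures predict an algebraic counterpart of this fact.
For hyperbolic curves, such results were obtained by Tamagawa and
Mochizuki, and by Stix over finitely generated fields of positive
characteristic (see \cite{Ta,Mo,St}). They concern isomorphisms or
dominant morphisms, and depend on the Galois group of the ground field.
Also, in characteristic $p>0$, the \'etale fundamental group cannot tell
a universal homeomorphism from an isomorphism.

Finer invariants are obtained by allowing torsors under all finite group
schemes. For a commutative algebraic group $G$, the isogenies onto $G$
are classified by the profinite fundamental group $\varpi_1(G)$ of Serre
and Oort (see \cite{Se60,Oo}), which Brion has studied over an arbitrary
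field in \cite{Br}. He showed that $\varpi_1$ commutes with algebraic
extensions of a perfect field, but not with purely inseparable
extensions. He also raised the problems of understanding fundamental
groups over imperfect fields, notably for unipotent groups, and of
comparing $\varpi_1$ with other fundamental group schemes. Foremost among
these is Nori's group $\pi(X)$, which classifies the pointed torsors
under finite group schemes over a pointed variety $X$ (see \cite{No82}).

We show that over an imperfect field, all smooth affine varieties are
anabelian with respect to Nori's group. By a \emph{variety} we mean a
smooth connected quasi-projective $k$-scheme equipped with a
$k$-rational base point, and morphisms preserve base points. We denote
by $\pl(X)$ the largest pro-infinitesimal quotient of $\pi(X)$.

\begin{thm}
Let $k$ be an imperfect field of characteristic $p$, and let $X$, $Y$ be
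varieties over $k$, where $Y$ is affine.
\begin{enumerate}
\item[{\rm (i)}] If $X$ is affine as well, then every isomorphism of
$k$-group schemes $\pi(X)\to\pi(Y)$ is induced by a unique isomorphism
$X\to Y$.
\item[{\rm (ii)}] If $[k:k^p]>p$, or if $k$ is finitely generated, then
the map
\[ \Mor(X,Y)\longrightarrow \Hom(\pi(X),\pi(Y)) \]
is bijective.
\end{enumerate}
Both assertions also hold with $\pi$ replaced by $\pl$.
\end{thm}

There is no hyperbolicity or openness assumption, Frobenius is not
inverted, and $k$ may be separably closed. For instance, the
automorphism group of $\pi(\bG_a)$ is $k^{\times}$. Both assertions fail
for $\pi$ over an algebraically closed field, and also for non-affine
varieties (Examples \ref{ex:final}).

The closest earlier work that we know is that of Romagny, Tonini and
Zhang \cite{RTZ}. Over a perfect ground field, they propose an analogue
of the Neukirch--Uchida theorem for the local fundamental group of a
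function field $K$. They recover from that group the additive group
$K^{\rm perf}/K$ and its multiplicative analogue, and point out the
difficulty of relating the two. The abelianization of $\pi$ of a curve
is expressed in terms of $\varpi_1$ of generalized Jacobians by
Yamashiro \cite{Ya}, who extends work of Cais and Otabe. A section
conjecture for Nori's group was formulated by Borne and Vistoli
\cite{BV}, whose treatment of unpointed torsors we use.

Our approach rests on the description of torsors under commutative group
schemes of height one by differential forms, due to Artin and Milne
\cite{AM}. The forms are absolute, so that an element
$t\in k\setminus k^p$ provides the nonzero form $dt$ on every variety.
In Section \ref{sec:forms}, we use a homomorphism $\pl(X)\to\pl(Y)$ to
transport the forms $h^p\,dt$, and twisted versions of them, from $Y$ to
$X$. Extensions by $\mu_p$ show that this transport preserves $k$-linear
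relations, up to forms all of whose scalar multiples vanish in
$H^2(X,\mu_p)$ (Proposition \ref{prop:transport}). These error terms are
estimated in Section \ref{sec:negligible}.

Section \ref{sec:hom} contains the proof of the theorem. If the
transported forms are large compared with the errors, then an
approximate multiplicativity yields a morphism $X\to Y$ (Proposition
\ref{prop:morphism}). The passage from approximate to exact
multiplicativity is Baker's argument from \cite{Ba}. Otherwise, we show
that all transported torsors are tame at infinity, by studying leading
terms of connections in the spirit of Kato's refined Swan conductor (see
\cite{Ka}). The Riemann--Roch theorem then forces the homomorphism to be
trivial (Proposition \ref{prop:trivial}). In Section \ref{sec:groups} we
return to commutative algebraic groups, and show that the group law is
encoded in the epimorphism $\pi(G)\to\varpi_1(G)$.

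We do not know whether (ii) holds for the remaining imperfect fields,
namely those with $[k:k^p]=p$ which are not finitely generated.

\section{Torsors and differential forms}
\label{sec:forms}

Throughout, $k$ is imperfect of characteristic $p$, and $X$, $Y$ are
varieties with base points $x$, $y$. We assume that $Y$ is affine, and
set $A:=\cO(Y)$ and $K:=k(X)$.

\subsection{Fundamental group schemes}
\label{subsec:nori}

Recall from \cite[Chap.~II]{No82} that $\Hom(\pi(X),N)$ is the set of
isomorphism classes of pointed $N$-torsors over $X$, for any finite
$k$-group scheme $N$. These have no nontrivial automorphisms. Moreover,
$\pi$ commutes with separable algebraic field extensions (see also
\cite[\S 6]{BV}). The following is the universal property of the
fundamental gerbe of \cite[\S 5]{BV}.

\begin{lemma}\label{lem:unpointed}
The functor $P\mapsto P_x$ is an equivalence from $N$-torsors over $X$
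to $N$-torsors over $k$ equipped with a commuting action of $\pi(X)$. If
$N$ is infinitesimal, this action factors through $\pl(X)$.
\end{lemma}

\begin{proof}
The scheme of isomorphisms from $P_x\times X$ to $P$ is a pointed torsor
under $\underline{\rm Aut}_N(P_x)$, a form of $N$. It corresponds to a
unique homomorphism $\pi(X)\to\underline{\rm Aut}_N(P_x)$. Twisting by
the universal torsor gives a quasi-inverse.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\pi(X)\to\Gamma$ be an epimorphism onto a finite constant group,
with kernel $\pi'$, and let $X'\to X$ be the corresponding pointed Galois
cover. Then $\pi(X')=\pi'$.
\end{lemma}

\begin{proof}
By Weil restriction, $N$-torsors over $X'$ are equivalent to lifts of the
$\Gamma$-torsor $X'$ to the finite group scheme $N^{\Gamma}\rtimes\Gamma$.
Likewise, $\pi'$-equivariant $N$-torsors over $k$ are equivalent to such
lifts of the $\pi(X)$-equivariant torsor $\Gamma$. Now apply Lemma
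\ref{lem:unpointed} and pass to pointed objects.
\end{proof}

\begin{lemma}\label{lem:faithful}
The map $\Mor(X,Y)\to\Hom(\pl(X),\pl(Y))$ is injective.
\end{lemma}

\begin{proof}
Let $g,g'$ have the same image, and let $f\in A$ vanish at $y$. For any
power $q$ of $p$, the pointed $\alpha_q$-torsor $z^q=f$ has isomorphic
pull-backs under $g$ and $g'$. So $g^*f-g'^*f$ is a $q$th power that
vanishes at $x$. As $q$ is arbitrary, it is zero.
\end{proof}

From now on, and until Subsection \ref{subsec:proof}, we fix a
homomorphism
\[ \varphi:\pl(X)\longrightarrow\pl(Y). \]
Let $M$ be a commutative infinitesimal group scheme on which $\pl(Y)$
acts through a finite quotient $N$. Denote by $M_Y$, $M_X$ the
corresponding twisted forms. Applying Lemma \ref{lem:unpointed} to
$M\rtimes N$ identifies the flat cohomology group $H^1(Y,M_Y)$ with the
group of classes of $\pl(Y)$-equivariant $M$-torsors over $k$.
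Restriction along $\varphi$ thus yields a homomorphism
\begin{equation}\label{eqn:transport}
\varphi^*:H^1(Y,M_Y)\longrightarrow H^1(X,M_X).
\end{equation}
It is natural in $M$ and compatible with restriction to the base points.
For a trivial action, it fixes the classes coming from $H^1(k,M)$.

\subsection{Representations}
\label{subsec:rep}

By a \emph{representation}, we mean a finite-dimensional representation
$V$ of $\pl(Y)$. It defines a vector bundle $E(V)$ on $Y$ and, via
$\varphi$, a vector bundle $\cE(V)$ on $X$. Denote by $F$ the Frobenius
morphism and by $V^{(n)}$ the $n$th Frobenius twist, so that
$F^{n*}E(V)=E(V^{(n)})$. We say that $V$ has \emph{height $\leq n$} if
$V^{(n)}$ is trivial. This holds for $n\gg0$.

Identify $V$ with $k^r$, and write $e^{[q]}$ for the coordinatewise $q$th
power of a vector $e$. Let $V$ have height $\leq n$, and set $q=p^n$. The
trivialization of $F^{n*}E(V)$ identifies the sections of $E(V)$ with a
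projective $A^q$-submodule
\[ E_n\subset A^r,\quad\text{such that}\quad
E_n\otimes_{A^q}A=A^r,\quad E_n(y)=(k^q)^r. \]
Conversely, such a submodule is the same as a pointed torsor under the
kernel of $F^n$ in $\GL_r$, that is, a representation of height $\leq n$
(compare \cite[\S 2]{RTZ}). We have
$E_{n+1}=\{e^{[p]}\mid e\in E_n\}$. In the same way, the generic fiber
of $\cE(V)$ is identified with a $K^q$-structure $\cE_n\subset K^r$. It
determines the action of $\pl(X)$ on $V$, since the bundle is recovered
as $\cE_n\cap\cO_X^r$.

For $u\in\GL_r(A)$ with $u(y)=1$, let $V_{u,n}$ be the representation
with $E_n=u\,(A^q)^r$. Its torsor is the pull-back of
$F^n:\GL_r\to\GL_r$ under $u$, and $V_{u,n+m}^{(m)}=V_{u,n}$.

\begin{lemma}\label{lem:cofinal}
Every representation $V$ of height $\leq n$ is a summand of some
$V_{u,n}$.
\end{lemma}

\begin{proof}
Choose a bundle $E'$ on $Y$ such that $E(V)\oplus E'$ is free. Then
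$F^{n*}E'$ is stably free, and we may assume it free by enlarging $E'$.
A trivialization of $F^{n*}E'$, suitably normalized at $y$, yields a
representation $V'$ of height $\leq n$ with $E(V')=E'$. Then
$V\oplus V'$ has the required form.
\end{proof}

We will often use the following special case. For $f\in A$ with
$f(y)=0$, let $V_f$ be the two-dimensional representation of height
$\leq1$ for which $E_1$ has basis $(1,0)$, $(f,1)$. It factors through
$\alpha_p\subset\GL_2$. Hence $\cE_1$ has a basis $(1,0)$, $(a_f,1)$,
where $a_f\in K$ is any local equation of the pointed $\alpha_p$-torsor
on $X$ obtained from $z^p=f$ via $\varphi$.

\subsection{Forms and $p$-bases}
\label{subsec:pbases}

We denote by $\Omega$ the differential $1$-forms over $\bF_p$, by $Z$ the
closed forms, and by $C:Z\to\Omega$ the Cartier operator. Let $B_0=0$ and
$B_{n+1}=C^{-1}(B_n)$. Thus $B_1$ consists of the locally exact forms,
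and $B_n$ is a module over the $p^n$th powers.

Fix a $p$-basis of $k$ and an element $t$ of it. Adding a separating
transcendence basis gives a $p$-basis $\cB$ of $K$. For $q=p^n$, the
monomials $b^I$ in $\cB$ with exponents in $[0,q)$ form a $K^q$-basis of
$K$, and the $b^I\dlog b$ ($b\in\cB$) form one of $\Omega_K$. We call
these the \emph{monomial bases}. By induction on $n$, the space $B_n(K)$
has the $K^q$-basis
\begin{equation}\label{eqn:Bn}
b^I\dlog b^J,\quad\text{where } I=p^sJ\neq0 \text{ and }
J\not\equiv0 \bmod p.
\end{equation}
In particular, $t^j\,dt\in B_n$ for $0\leq j\leq q-2$.

\begin{lemma}\label{lem:Bn}
Let $q=p^n$ with $n\geq2$. There exist $K^q$-linear endomorphisms
$\ell_0,\dots,\ell_{q-2}$ of $\Omega_K$, with matrix entries in $\bF_p$
in the monomial basis, such that $\ell_j$ vanishes on $t^{-j}B_n(K)$ and
$\eta-\sum_j\ell_j(\eta)\in K^q\,dt$ for all $\eta\in\Omega_K$.
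\end{lemma}

\begin{proof}
By (\ref{eqn:Bn}), the subspaces $t^{-j}B_n(K)$ are defined over $\bF_p$
and graded by the exponent $I$ modulo $q$. So it suffices to show that
every nonzero homogeneous element $\eta$ of their intersection lies in
$K^q\,dt$. As $\eta$ and $t\eta$ are closed, $dt\wedge\eta=0$. We may
therefore assume that $\eta=t^i\,b^{I'}\dlog t$, where $t$ does not occur
in $b^{I'}$.

Choose $j\in[0,q-2]$ such that $q/p$ divides $i+j$. If $I'\neq0$, then
the element (\ref{eqn:Bn}) having the degree of $t^j\eta$ involves some
$\dlog b$ with $b\neq t$, which is impossible. So $I'=0$. Then $q$ does
not divide $i+j$ for any $j\in[0,q-2]$, whence $i=1$.
\end{proof}

\subsection{Transport of forms}
\label{subsec:transport}

A form $\eta\in H^0(X,\Omega)$ will be called \emph{negligible} if for
every $c\in k$, there exists $\zeta\in H^0(X,Z)$ such that
$c\,\eta=C\zeta-\zeta$. The negligible forms make up a $k$-vector space
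$\cN$.

For $V$ of height $\leq n$, we denote by $E_nB_n\subset\Omega_A^r$ the
image of $E_n\otimes_{A^q}B_n(A)$, and define
$\cE_nB_n\subset\Omega_K^r$ similarly. Maps defined on $A$ are applied to
vectors coordinatewise.

\begin{proposition}\label{prop:transport}
There is an additive map $\theta:A\to H^0(X,\Omega)$ such that
$\theta(ch)=c^p\theta(h)$ for $c\in k$. For any $V$ of height $\leq n-1$,
there is an additive map $\tau:E_nB_n\to\cE_nB_n$ with the following
properties.
\begin{enumerate}
\item[{\rm (i)}] It is natural in $V$, and is the identity on $B_n(k)$
when $V=k$.
\item[{\rm (ii)}] For all $e\in E_{n-1}$ and $0\leq j\leq p^n-2$, we have
\[ \tau(e^{[p]}\,t^j\,dt)-t^j\,\theta(e)\in\cN^r. \]
\end{enumerate}
The formation of $\theta$ commutes with pull-back under morphisms
$X_1\to X$.
\end{proposition}

\begin{proof}
Let $M$ be a commutative finite flat group scheme of height one over a
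smooth $\bF_p$-scheme $S$, with Lie algebra $\fm$ and $p$-operation $P$.
By \cite[\S 2]{AM} (see also \cite[III.5]{Mi}), there is a functorial
isomorphism
\begin{equation}\label{eqn:AM}
H^1(S,M)\cong\{\omega\in H^0(S,\fm\otimes F_*Z)\mid
(1\otimes C)\,\omega=(P\otimes1)\,\omega\}.
\end{equation}
This extends to $X$ and $Y$, which are filtered limits of smooth
$\bF_p$-schemes with affine transition maps.

Consider the commutative restricted Lie algebra
\[ \fm=V\oplus V^{(1)}\oplus\cdots\oplus V^{(n-1)}, \]
where $P$ maps each summand to the next by $v\mapsto v^{[p]}$, and kills
the last one. The group $\pl(Y)$ acts on $\fm$, and hence on the
corresponding group scheme $M$ of height one. By (\ref{eqn:AM}), an
element of $H^1(Y,M_Y)$ is a sequence of forms
$\omega_i\in E(V)\otimes F^i_*Z$ ($1\leq i\leq n$) with $C\omega_1=0$ and
$C\omega_{i+1}=\omega_i$. Taking the last term identifies $H^1(Y,M_Y)$
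with $E_nB_n$. The same description holds on $X$, and we define $\tau$ as
the map (\ref{eqn:transport}). Its values are regular on $X$, and (i)
holds. For $V=k$, the maps $\tau$ for different $n$ are compatible, by
naturality for the inclusions of the last summands. We set
\[ \theta(h):=\tau(h^p\,dt). \]
Naturality for the endomorphisms of $V=k$, with $n=1$, gives
$\theta(ch)=c^p\theta(h)$.

Next, let $\omega\in E_nB_n$, and let $\chi$ be a linear form on the
trivial representation $V^{(n)}=k^r$ such that $\chi(\omega)=0$. We claim
that $\chi(\tau\omega)\in\cN$. Make $\fm\oplus k\mathbf{e}$ into a
commutative restricted Lie algebra by setting $P(\mathbf{e})=\mathbf{e}$,
and $P(v)=\chi(v^{[p]})\,\mathbf{e}$ for $v\in V^{(n-1)}$, with $P$
unchanged on the other summands. This defines an equivariant extension
$M'$ of $M$ by $\mu_p$. By (\ref{eqn:AM}), its cohomology classes are the
pairs $(\omega,\zeta)$ with $\zeta$ closed and
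$C\zeta-\zeta=\chi(\omega)$. So $(\omega,0)$ is a class on $Y$. Its image
under $\varphi^*$ is a pair $(\tau\omega,\zeta)$ with
$C\zeta-\zeta=\chi(\tau\omega)$. Since the same applies to $c\chi$ for
all $c\in k$, the claim follows.

To obtain (ii), write $e=(h_1,\dots,h_r)$ and apply the claim to
$V\oplus k$, to $\omega=(e^{[p]}t^jdt,\,h_i^p\,dt)$, and to
$\chi={\rm pr}_i-t^j\,{\rm pr}_{r+1}$.
\end{proof}

\section{Negligible forms}
\label{sec:negligible}

We say that $k$ is \emph{good} if it satisfies the assumption of part
(ii) of the theorem. Thus, either $[k:k^p]>p$ or $k$ is a global function
field. If $k$ is not good, then $[k:k^p]=p$.

\subsection{Boundary valuations}
\label{subsec:val}

Fix a normal projective compactification $\oX$ of $X$. The prime divisors
contained in $\oX\setminus X$ define finitely many \emph{boundary
valuations}. Let $v$ be one of them, with absolute value $|\cdot|$, ring
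$\cO_v$ and residue field $\kappa$. Note that $|\cdot|$ is trivial on
$k$. A family $(e_\nu)$ in a normed space is \emph{orthogonal} if
$|\sum a_\nu e_\nu|=\max|a_\nu||e_\nu|$ for all scalars $a_\nu$.

\begin{lemma}\label{lem:adapted}
There is a $p$-basis $\cB_v$ of $K$, differing from $\cB$ by finitely
many elements, which consists of a uniformizer and of units lifting a
$p$-basis of $\kappa$. Its monomials with exponents in $[0,q)$ are
orthogonal over $K^q$.
\end{lemma}

\begin{proof}
Choose $t_1,\dots,t_s$ in the $p$-basis of $k$ such that $\oX$ and the
divisor are defined over $k_0=k^p(t_1,\dots,t_s)$. Then
$\cO_v=\cO_0\otimes_{k_0}k$, where $\cO_0$ is a discrete valuation ring
with the same uniformizer, with fraction field $K_0\supset K^p$ and
residue field $\kappa_0\supset\kappa^p$. Computing degrees over
transcendence bases gives $[K_0:K^p]=p^{s+d}$ and
$[\kappa_0:\kappa^p]=p^{s+d-1}$, where $d=\dim X$. Take a uniformizer of
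$\cO_0$, lifts to $\cO_0$ of a $p$-basis of $\kappa_0/\kappa^p$, and the
remaining elements of the $p$-basis of $k$. The monomials in these are
orthogonal, and they span $K$ for degree reasons.
\end{proof}

We norm differential forms of any degree by declaring the exterior
products of the $\dlog b$ ($b\in\cB_v$) to be orthonormal. Let
$\partial_b$ denote the derivations dual to the $\dlog b$. Then
$\partial_b^p=\partial_b$ and $|\partial_ba|\leq|a|$, so that
$|d\eta|\leq|\eta|$. We extend $C$ to all of $\Omega_K$ by sending
$a\dlog b$ to $a_0\dlog b$, where $a_0^p$ is the constant term of $a$ in
its expansion over $K^p$ in the monomials of $\cB_v$. Then
\begin{equation}\label{eqn:C}
C(a^p\eta)=a\,C(\eta),\qquad |C\eta|\leq|\eta|^{1/p}.
\end{equation}

\begin{lemma}\label{lem:poles}
For all $\eta\in\cN$ and $c\in k$, we have $|d\eta|\leq1$ and
$|dc\wedge\eta|\leq1$.
\end{lemma}

\begin{proof}
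Let $R=\max(1,|\eta|)$. As $v$ is discrete, there is $m\geq1$ such that
$C^m$ maps the forms of norm $\leq R$ to forms of norm $\leq1$. Given
$\mu\in k$, write $\mu^{p^m}\eta=C\zeta-\zeta$ with $\zeta$ closed. Then
$|\zeta|\leq R$ by (\ref{eqn:C}), and
\[ \sum_{i=0}^{m-1}\mu^{p^{m-i}}\,C^i\eta=C^m\zeta-\zeta. \]
Applying $d$, we see that $\sum_i\mu^{p^{m-i}}\,d(C^i\eta)$ lies in the
unit ball for all $\mu\in k$. This ball is a vector space over the
infinite field $k$, and hence contains each coefficient. In particular,
$|d\eta|\leq1$. Applying this to $c\eta$ gives the second inequality.
\end{proof}

\subsection{Small sets}
\label{subsec:small}

We now define the \emph{small} subsets $S$ of $K^r$ or $\Omega_K^r$.
\begin{itemize}
\item If $k$ is good, $S$ is small if it is bounded at every boundary
valuation.
\item Otherwise, $S$ is small if there is an integer $\beta$ with the
following property: for every power $Q$ of $p$, the set $S$ is contained
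in the sum of a $kK^Q$-subspace of dimension $\leq\beta$ and a
finite-dimensional $k$-subspace.
\end{itemize}

\begin{lemma}\label{lem:small}
Smallness is preserved by sums, by $k$-linear spans, by multiplication by
an element of $K$, and by $K^q$-linear maps whose matrices in the
monomial bases have entries in $\bF_p$.
\end{lemma}

\begin{proof}
Only the last assertion needs an argument. If $k$ is good, it suffices to
note that a set is bounded at $v$ if and only if its coordinates in the
monomial basis are uniformly bounded. This is clear for the monomials in
$\cB_v$. As $\cB$ and $\cB_v$ differ by finitely many elements, the change
of monomial bases of $K$ is block diagonal with one finite block repeated.
Likewise, the two families of forms $\dlog b$ are related by a matrix
which is the identity outside a finite block.

If $k$ is not good, then for $Q\geq q$, a $kK^Q$-subspace of dimension
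$\beta$ has dimension $\leq q\beta$ over $k^qK^Q\subset K^q$. Also,
$[k:k^q]$ is finite. So every $K^q$-linear map preserves smallness.
\end{proof}

Together with Lemma \ref{lem:Bn}, this yields:

\begin{corollary}\label{cor:approx}
Let $q=p^n$ with $n\geq2$. For any small $S\subset\Omega_K$, there is a
small $S'\subset\Omega_K$ such that
\[ \bigcap_{j=0}^{q-2}\big(t^{-j}B_n(K)+S\big)\subset K^q\,dt+S'. \]
\end{corollary}

\begin{proposition}\label{prop:negligible}
The space $\cN$ is small.
\end{proposition}

\begin{proof}
Assume first that $[k:k^p]>p$, and choose $t'\in k$ such that
$dt\wedge dt'\neq0$. Let $\eta$ run over $\cN$, and fix a boundary
valuation. Since $dt\wedge\eta$ is bounded by Lemma \ref{lem:poles},
$\eta$ lies within a bounded distance of some $a\,dt$. Since
$dt'\wedge\eta$ is bounded, so is $a$. Thus, $\cN$ is bounded.

Next, let $k$ be a global function field. We show that $\cN=0$. Let
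$\eta\in\cN$ and $z\in X(k')$, where $k'/k$ is finite and separable.
Choose a place $w$ of $k$ such that $k'$ embeds in $k_w$. The trace to
$\bF_p$ of the residue at $w$ vanishes on the image of $C-1$, and hence
on $c\,z^*\eta$ for all $c\in k$. As $k$ is dense in $k_w$, it follows
that $z^*\eta=0$. Now write $\eta=a_0\,dt+\sum a_i\,dz_i$ in \'etale
coordinates $z_1,\dots,z_d$ on an open subset of $X$. The points over the
separable closure $k_s$ with all $z_i\in k_s^p$ are dense, so $a_0=0$.
The points with $z_i\in t+k_s^p$ and the other coordinates in $k_s^p$ are
dense too, so $a_i=0$.

Finally, assume that $k$ is not good, so that $\Omega_k=k\,dt$. Set
$\cN_m=\cN\cap kK^{p^m}dt$ for $m\geq0$. It suffices to show that each
$\cN/\cN_m$ is finite-dimensional. The regular $2$-forms on $X$ of norm
$\leq1$ at all boundary valuations form a finite-dimensional space. Also,
$\cN_0$ is the kernel of $\eta\mapsto dt\wedge\eta$ on $\cN$, and $\cN_1$
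is the kernel of the $k$-linear map $d$ on $\cN_0$. So $\cN/\cN_1$ is
finite-dimensional by Lemma \ref{lem:poles}.

Let $\eta=\sum_{j<p}a_j^p\,t^j\,dt\in\cN_1$. For $c\in k$, the form
$c\,a_j\,dt$ is the image under $C$ of the closed negligible form
$c^pt^{p-1-j}\eta$. Hence $a_j\,dt\in\cN$. Moreover, $\eta\in\cN_{m+1}$
whenever all the $a_j\,dt$ lie in $\cN_m$. Thus $\cN_1/\cN_{m+1}$, viewed
as a vector space over $k^p\cong k$, is a subquotient of
$(\cN/\cN_m)^{\oplus p}$. We conclude by induction.
\end{proof}

\begin{corollary}\label{cor:main}
Let $V$ have height $\leq n-1$, where $n\geq2$. Then
$\theta(E_{n-1})\subset\cE_n\,dt+S$ for some small set $S$.
\end{corollary}

\begin{proof}
Let $w\in\GL_r(K)$ have as its columns a basis of $\cE_n$. By Proposition
\ref{prop:transport}, we have
$w^{-1}\theta(E_{n-1})\subset t^{-j}B_n(K)^r+w^{-1}\cN^r$ for
$0\leq j\leq p^n-2$. Now apply Proposition \ref{prop:negligible} and
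Corollary \ref{cor:approx} to each coordinate.
\end{proof}

\section{Homomorphisms of fundamental group schemes}
\label{sec:hom}

If $\varphi$ is induced by a morphism $g$, then $\theta(h)=(g^*h)^p\,dt$.
This suggests distinguishing two cases, according as $\theta(A^p)$ is
small or not.

\subsection{Construction of a morphism}
\label{subsec:morphism}

\begin{proposition}\label{prop:morphism}
If $\theta(A^p)$ is not small, then $\varphi$ is induced by a morphism
$X\to Y$.
\end{proposition}

\begin{proof}
Let $\vartheta(h)\in K$ be the coefficient of $dt$ in $\theta(h)$,
relative to the basis $(db)_{b\in\cB}$. For two functions of $h\in A$,
we write $\equiv$ if their difference takes its values in a small set.
Corollary \ref{cor:main} for $V=k$ shows that $\vartheta(A^p)$ is not
small. It also yields, for each $q=p^n$ with $n\geq2$, a function
$w_n:A\to K^q$ such that
\begin{equation}\label{eqn:w}
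\vartheta(h^{q/p})\equiv w_n(h).
\end{equation}

We claim that for any $\xi\in A$, there is $g(\xi)\in K$ such that
\begin{equation}\label{eqn:mult}
\vartheta(\xi^ph^p)\equiv g(\xi)^{p^2}\,\vartheta(h^p).
\end{equation}
For $\xi\in k$, this holds with $g(\xi)=\xi$. By additivity, we may thus
assume that $\xi(y)=0$. Apply Corollary \ref{cor:main} to $V_f$, where
$f=t\xi^p$, with $n=2$. The vector $(fh^p,h^p)$ lies in $E_1$, and
$\cE_2$ has basis $(1,0)$, $(a_f^p,1)$. Therefore,
\[ \vartheta(fh^p)-a_f^p\,\vartheta(h^p)
\equiv t^p\,w_2(\xi h)-a_f^p\,w_2(h) \]
lies in the sum of $K^{p^2}$ and a small set. Let
$\lambda:K\to K^{p^2}$ be the coefficient of $t^p$ in the monomial basis.
Applying $\lambda$ gives $w_2(\xi h)\equiv\lambda(a_f^p)\,w_2(h)$, which
proves the claim.

Since $\vartheta(A^p)$ is not small, $g(\xi)$ is uniquely determined by
(\ref{eqn:mult}). It follows that $g$ is additive. It is multiplicative
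too, because
\[ \vartheta(\xi^p\xi'^ph^p)\equiv g(\xi)^{p^2}\vartheta(\xi'^ph^p)
\equiv g(\xi)^{p^2}g(\xi')^{p^2}\vartheta(h^p). \]
So $g:A\to K$ is a homomorphism of $k$-algebras.

Next, $w_n(A)$ is not small for any $n\geq2$. Otherwise,
$\vartheta(A_0^p)$ would be small, where $A_0=kA^{q/p^2}$. As $A$ is a
finite $A_0$-module, $\vartheta(A^p)$ would then be small by
(\ref{eqn:mult}).

Now let $V$ be any representation, and choose $n\geq2$ such that $V$ has
height $\leq n-2$. Let $e\in E_{n-1}$. Its coordinates lie in $A^p$, so
that (\ref{eqn:w}) and (\ref{eqn:mult}) give
\[ \vartheta(h^{q/p}e)\equiv w_n(h)\,g(e)^{[p]}. \]
The left-hand side lies in the sum of $\cE_n$ and a small set, by
Corollary \ref{cor:main}. Let $\lambda:K^r\to K^q$ be a finite
$K^q$-linear combination of monomial coordinates that vanishes on
$\cE_n$. Then $w_n(h)\,\lambda(g(e)^{[p]})\equiv0$, and hence
$\lambda(g(e)^{[p]})=0$. Such forms $\lambda$ cut out the
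finite-dimensional space $\cE_n$, so that $g(E_n)\subset\cE_n$. As
$g(E_n)$ spans $K^r$ over $K$, we obtain
\begin{equation}\label{eqn:equal}
\cE_n=K^q\,g(E_n).
\end{equation}
By taking $p$th roots, this holds whenever $V$ has height $\leq n$.

Apply (\ref{eqn:equal}) to $V_f$, where $f=t\xi^p$ and $\xi(y)=0$. This
gives $g(\xi)^p\,dt=da_f$. The right-hand side is regular on $X$, and it
pulls back to zero in $\Omega_k$ under $x$, since the corresponding
torsor is pointed. As $dt$ is locally part of a basis of $\Omega_X$, the
function $g(\xi)$ is regular on $X$ and vanishes at $x$. Thus $g$ defines
a morphism $X\to Y$. By (\ref{eqn:equal}), the homomorphisms $\pl(g)$ and
$\varphi$ agree in every representation, and hence are equal.
\end{proof}

\begin{lemma}\label{lem:iso}
Assume that $k$ is not good, $X$ is affine of positive dimension, and
$\varphi$ is an isomorphism. Then $\theta(A^p)$ is not small.
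\end{lemma}

\begin{proof}
Let $f\in A$ vanish at $y$. Apply Proposition \ref{prop:transport} to
$V_f$, with $n=3$ and $e=(f^p,1)$. The second coordinate of
$\tau(e^{[p]}t^jdt)$ is $t^jdt$, by naturality. Hence
\[ \theta(f^p)-a_f^{p^2}dt\in t^{-j}B_3(K)+\cN
\qquad(0\leq j\leq p^3-2). \]
Suppose that $\theta(A^p)$ is small. By Corollary \ref{cor:approx}, all
the $a_f^{p^2}$ then lie in $K^{p^3}+S$ for a single small set $S$. By
our assumptions, every regular function on $X$ vanishing at $x$ is of the
form $a_f$. Choose such a function $\delta\neq0$, take
$a_f=t\,\delta^{mp}$ with $m\geq1$, and extract the coefficient of
$t^{p^2}$. This shows that $k[\gamma]$ is small, where
$\gamma=\delta^{p^3}$.

So for every $Q$, there is a $kK^Q$-subspace $U_Q\subset K$ of dimension
$\leq\beta$ such that $k[\gamma]$ has a finite-dimensional image in
$K/U_Q$. This image is a torsion-free $k[\gamma^Q]$-module, and hence is
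zero. Thus, $\gamma$ has degree $\leq\beta$ over $kK^Q$. It follows that
a fixed power of $\gamma$ lies in $\bigcap_QkK^Q=k$, a contradiction.
\end{proof}

\subsection{Tameness}
\label{subsec:tame}

In this subsection, we fix a boundary valuation $v$, and we assume that
all elements of $\cN$ and of $\theta(A^p)$ have norm at most some constant
$c\geq1$. We write $\cE(V)$ for the generic fiber of that bundle.

Let $L$ be the perfect closure of $K$, with the unique extension of
$|\cdot|$ and valuation ring $\cO_L$. A torsor over $K$ under an
infinitesimal group scheme has a unique $L$-point. This gives an
embedding
\[ \cE(V)=\{e\in L^r\mid e^{[q]}\in\cE_n\}\subset V\otimes_kL, \]
natural in $V$ and compatible with tensor products. We equip
$V\otimes_kL$ with the norm whose unit ball is $V\otimes_k\cO_L$. By Lemma
\ref{lem:adapted} and Gaussian elimination, $\cE(V)$ has an orthogonal
$K$-basis, which can be chosen to contain a basis of any given subspace.

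We say that $V$ is \emph{tame} if some orthogonal $K$-basis of $\cE(V)$
is orthogonal over $L$. Then $V\otimes_kL=\cE(V)\otimes_KL$ carries the
tensor product norm, and hence every orthogonal $K$-basis has this
property.

The space $\cE(V^{(1)})=F^*\cE(V)$ has a canonical connection $\nabla$,
with horizontal sections $\cE(V)^{[p]}$. Its components
$\nabla_b=\nabla_{\partial_b}$ ($b\in\cB_v$) commute and satisfy
$\nabla_b^p=\nabla_b$.

\begin{lemma}\label{lem:lift}
Let $\varepsilon:V\to k$ be a surjective map of representations, and
assume that $V^{(1)}$ is tame. Then there exists $a\in\cE(V^{(1)})$ such
that $|\nabla a|\leq c$ and $\varepsilon(\nabla a)=dt$.
\end{lemma}

\begin{proof}
Choose $m\geq2$ such that $V$ has height $\leq m-2$, and set $Q=p^{m-1}$.
As $Y$ is affine, there is $e\in E_{m-1}$ with $\varepsilon(e)=1$. Its
coordinates lie in $A^p$. By Proposition \ref{prop:transport}, the form
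$\omega=\tau(e^{[p]}t^{Q-1}dt)\in\cE_mB_m$ satisfies $|\omega|\leq c$ and
$\varepsilon(\omega)=t^{Q-1}dt$. The form
$\omega'=(1\otimes C^{m-1})\,\omega$ lies in
$\cE(V)\otimes F_*B_1=\nabla\cE(V^{(1)})$, and $\varepsilon(\omega')=dt$.

Let $(e_\nu)$ be an orthogonal basis of $\cE(V^{(1)})$, and write
$\omega=\sum e_\nu^{[Q]}\eta_\nu$. By tameness,
$|e_\nu|^Q|\eta_\nu|\leq c$. Since $\omega'=\sum e_\nu\,C^{m-1}\eta_\nu$,
we get $|\omega'|\leq c^{1/Q}\leq c$ from (\ref{eqn:C}).
\end{proof}

Let $W_2$ denote the ring scheme of Witt vectors of length two, and let
$\cG$ be the smooth algebraic group over $\bF_p$ with
$\cG(R)=\GL_r(W_2(R))$.

\begin{lemma}\label{lem:witt}
Let $R$ be an $\bF_p$-algebra, and let $D\in\Lie(\cG)\otimes R$ be killed
by the $p$-operation. Then every entry of the image of $D$ in
$\Lie(\GL_r)\otimes R$ has zero $p$th power.
\end{lemma}

\begin{proof}
The element $D$ is the differential of a homomorphism
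$\gamma:\alpha_{p,R}\to\cG_R$, which we view as a matrix over
$W_2(R[s]/(s^p))$. Consider Serre's map
$\delta(a_0,a_1)=a_0^{p-1}da_0+da_1$ from $W_2$ to differential forms over
$R$ (see \cite{Se58}). It is additive and satisfies
$\delta(aa')=a_0^p\,\delta(a')+a_0'^p\,\delta(a)$. The image of $\gamma$
in $\GL_r$ is killed by Frobenius, and hence
$\delta(\gamma(s+s'))=\delta(\gamma(s))+\delta(\gamma(s'))$. So the
entries of $\delta(\gamma)$ lie in $R\,ds$. On the other hand, the
coefficient of $s^{p-1}ds$ in $\delta(a_0,a_1)$ is the $p$th power of the
coefficient of $s$ in $a_0$.
\end{proof}

\begin{proposition}\label{prop:tame}
Every representation is tame.
\end{proposition}

\begin{proof}
Trivial representations are tame. Assume that all representations of
height $\leq n-1$ are tame. Consider a homomorphism $\pl(Y)\to N$, where
$N$ is an infinitesimal group scheme of height $\leq n$. For any
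representation $V$ of $N$, the twist $V^{(1)}$ is tame. For $b\in\cB_v$,
let $\rho_b(V)$ be the maximum of $1$ and the operator norm of $\nabla_b$
on $\cE(V^{(1)})$. Let $\rho_b(N)$ be its value at the regular
representation, so that $\rho_b(V)\leq\rho_b(N)$ for all $V$.

\smallskip

\emph{Step 1: the leading term.} Assume that $\rho:=\rho_b(N)>1$. Choose
$\sigma\in L$ with $|\sigma|=\rho^{-1}$, and set $R=\cO_L/(\sigma)$. Let
$\xi_V$ be the $L$-linear endomorphism of $V^{(1)}\otimes L$ which agrees
with $\nabla_b$ on a chosen orthogonal basis of $\cE(V^{(1)})$. Then
$\nabla_b-\xi_V$ has norm $\leq1$ on $\cE(V^{(1)})$. By tameness, the
norm of an $L$-linear map on $V^{(1)}\otimes L$ can be computed on
$\cE(V^{(1)})$. So, modulo operators of norm $\leq1$, the $\xi_V$ are
natural in $V$ and satisfy the Leibniz rule for tensor products.

The reductions of the $\sigma\xi_V$ modulo $\sigma$ therefore form a
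tensor derivation of the functor $V\mapsto V^{(1)}\otimes R$. By Tannaka
duality, they come from an element
\[ D\in\Lie(N^{(1)})\otimes R, \]
which is nonzero modulo the maximal ideal of $R$. As
$\nabla_b^p=\nabla_b$, we have $|\xi_V^p|\leq\rho^{p-1}$. Hence $D^p=0$.

\smallskip

\emph{Step 2: $\rho_b(N)$ is bounded independently of $N$.} Keep the
notation of Step 1, and view $D$ as an invariant derivation of the local
ring $\cO(N^{(1)})\otimes R$. Choose $f$ in the augmentation ideal such
that $Df$ is a unit. Then $D^{p-1}(f^{p-1})$ is a unit killed by $D$, so
that $1$ lies in the image of $D^{p-1}$.

Take for $V$ the dual of the regular representation, and for
$\varepsilon:V\to k$ the evaluation at the function $1$. By the above,
$\varepsilon$ factors through $D^{p-1}$ on $V^{(1)}\otimes R$. This gives
\begin{equation}\label{eqn:aug}
|\varepsilon(w)|\leq
\max\big(\rho^{-1}|w|,\ \rho^{1-p}|\nabla_b^{p-1}w|\big)
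\quad\text{for all } w\in\cE(V^{(1)}),
\end{equation}
since $\nabla_b^{p-1}-\xi_V^{p-1}$ has norm $\leq\rho^{p-2}$.

Fix $b_0\in\cB_v$ such that $\partial_{b_0}t\neq0$. Let $a$ be as in Lemma
\ref{lem:lift}, and take $w=\nabla_{b_0}a$. Then
$\varepsilon(w)=\partial_{b_0}t$ and $|w|\leq c$. If $b=b_0$, then
$\nabla_b^{p-1}w=w$, and (\ref{eqn:aug}) yields
$\rho\leq c/|\partial_{b_0}t|$. This bounds $\rho_{b_0}(N)$. For
arbitrary $b$, we have
$\nabla_b^{p-1}w=\nabla_b^{p-2}\nabla_{b_0}\nabla_ba$, and
(\ref{eqn:aug}) yields $\rho\leq c\,\rho_{b_0}(N)/|\partial_{b_0}t|$.

\smallskip

\emph{Step 3: $\rho_b(N)=1$.} Let $\rho^*<\infty$ be the supremum of the
$\rho_b(N)$. By Lemma \ref{lem:cofinal}, it is also the supremum of the
$\rho_b(V)$ for $V=V_{u,n}$. Consider such a $V$ with $\rho_b(V)>1$. Lift
$u$ to $\tilde u\in\cG(A)$ with $\tilde u(y)=1$, and pull back
$F^n:\cG\to\cG$ under $\tilde u$. This gives a homomorphism from $\pl(Y)$
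to the kernel $N$ of $F^n$ in $\cG_k$, and $V$ is a representation of
$N$. Apply Step 1 to this group, with $\rho=\rho_b(N)$. By Lemma
\ref{lem:witt}, the $p$th powers of the entries of $\sigma\xi_V$ lie in
$\sigma\cO_L$. This means that
\[ \rho_b(V)^p\leq\rho^{p-1}\leq(\rho^*)^{p-1}. \]
Taking the supremum over $V$ shows that $\rho^*=1$.

\smallskip

\emph{Step 4: conclusion.} Let $V$ have height $\leq n$. We have
$\cE(V^{(1)})=\bigoplus_Ib^I\,\cE(V)^{[p]}$, the sum being over the
monomials in $\cB_v$ with exponents in $[0,p)$. The summands are the joint
eigenspaces of the $\nabla_b$. On any finite partial sum, the projectors
are polynomials in the $\nabla_b$ over $\bF_p$, and hence have norm
$\leq1$ by Step 3. So the decomposition is orthogonal. Consequently, if
$(e_\nu)$ is an orthogonal $K$-basis of $\cE(V)$, then $(e_\nu^{[p]})$ is
one of $\cE(V^{(1)})$. The latter is orthogonal over $L$ because
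$V^{(1)}$ is tame. By taking $p$th roots, so is $(e_\nu)$.
\end{proof}

\subsection{The bounded case}
\label{subsec:bounded}

\begin{proposition}\label{prop:trivial}
If $k$ is good and $\theta(A^p)$ is small, then $\varphi$ is trivial.
\end{proposition}

\begin{proof}
Assume first that $X$ is a curve, and let $\Delta=\oX\setminus X$. By
Propositions \ref{prop:negligible} and \ref{prop:tame}, every
representation $V$ is tame at each point of $\Delta$. Extend $\cE(V)$ to
a vector bundle $\oE(V)$ on $\oX$ by taking the unit balls at these
points.

Let $V$ have dimension $r$ and height $\leq n$. At a point of $\Delta$
with uniformizer $z$, the bundle $\oE(V)$ has a basis which is orthogonal
over $L$, with norms in $(|z|,1]$. Hence
\[ \cO_{\oX}(-p^n\Delta)^r\subset F^{n*}\oE(V)\subset\cO_{\oX}^r. \]
So $\deg\oE(V)\geq-r\deg\Delta$. Moreover, any global section $e$ of
$\oE(V)$ satisfies $e^{[p^n]}\in k^r$, and evaluating at $x$ shows that
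$e\in V$. Thus, $H^0(\oX,\oE(V))$ is the subspace $V_0\subset V$ of
invariants of $\pl(X)$. By the Riemann--Roch theorem,
\begin{equation}\label{eqn:RR}
\dim H^1(\oX,\oE(V))\leq c_X\,r,\qquad
c_X:=1-\chi(\cO_{\oX})+\deg\Delta.
\end{equation}

Now take $V=V_{u,n}$. Let $m\geq1$, $Q=p^m$ and $U=V_{u,n+m}$, so that
$U^{(m)}=V$. The map $e\mapsto e^{[Q]}$ yields an exact sequence
\[ 0\longrightarrow\oE(U)\longrightarrow F^m_*\oE(V)
\longrightarrow\cQ\longrightarrow0. \]
Let $M$ be the kernel of the homomorphism of vector groups $F^m:U\to V$.
Then $H^1(X,M_X)=H^0(X,\cQ)$ and $H^1(k,M)=V/U^{[Q]}$.

We claim that every class in the image of $\varphi^*$ extends to a section
of $\cQ$ over $\oX$. Indeed, pushing out a $\pl(Y)$-equivariant $M$-torsor
under $M\to U$ gives an extension of representations
$0\to U\to\widetilde U\to k\to0$, together with an invariant vector
$s\in\widetilde U^{(m)}$ lifting $1$. The corresponding section of $\cQ$
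is locally represented, up to sign, by $\tilde e^{[Q]}-s$, where
$\tilde e$ is a local section of $\cE(\widetilde U)$ lifting $1$. At a
point of $\Delta$, choose an orthogonal basis of the generic fiber of
$\cE(\widetilde U)$ consisting of a basis of $\cE(U)$ and such a lift
$\tilde e$. By tameness, $\tilde e$ has minimal norm among the lifts of
$1$ to $\widetilde U\otimes L$. So $|\tilde e|=1=|s|$, which proves the
claim.

Since $Y$ is affine, the sections of $E(V)$ span its fiber $V$ at $y$.
Hence $H^1(Y,M_Y)\to H^1(k,M)$ is surjective. By the claim, so is the
restriction to $x$,
\[ H^0(\oX,\cQ)\longrightarrow V/U^{[Q]}. \]
As the cokernel of $V_0\to H^0(\oX,\cQ)$ embeds in $H^1(\oX,\oE(U))$, we
deduce from (\ref{eqn:RR}) that
\[ \dim_{k^Q}(V/V_0)\leq(c_X+1)\,r. \]
The right-hand side is independent of $m$, while $[k:k^Q]\geq Q$. So
$V_0=V$. In view of Lemma \ref{lem:cofinal}, $\varphi$ is trivial.

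We now turn to an arbitrary $X$ of positive dimension. The sheaf
$\Omega_{\oX}$ is the direct sum of a coherent sheaf and a free sheaf
generated by forms from $k$. Since $\theta(A^p)$ consists of regular forms
with bounded poles, it is contained in $S_1+S_2\,\Omega_k$ for some
finite-dimensional subspaces $S_1\subset H^0(X,\Omega)$ and
$S_2\subset\cO(X)$. So its restriction to any smooth connected curve
$X_1\subset X$ through $x$ is small. By the first part, $\varphi$ is
trivial on the image of $\pl(X_1)$.

Suppose that $\varphi$ is nontrivial. Then there is a representation $V$
such that $\pl(X)$ acts nontrivially on $V$, and trivially on $V^{(1)}$.
The canonical connection on $F^*\cE(V)=V^{(1)}\otimes\cO_X$ has a nonzero
matrix $\Theta$, which pulls back to zero on every $X_1$. By Bertini's
theorem, the tangent lines to these curves are dense in the projectivized
tangent bundle of $X$. So the entries of $\Theta$ vanish in
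$\Omega_{X/k}$, that is, they lie in $\cO_X\otimes_k\Omega_k$. Their
coefficients then vanish on every $X_1$. Hence $\Theta=0$, a
contradiction.
\end{proof}

\subsection{Proof of the main theorem}
\label{subsec:proof}

Uniqueness follows from Lemma \ref{lem:faithful} in all cases. For $\pl$,
part (ii) is the combination of Propositions \ref{prop:morphism} and
\ref{prop:trivial}. In the setting of (i), an isomorphism
$\pl(X)\to\pl(Y)$ is induced by a morphism: this follows from (ii) if $k$
is good, and from Lemma \ref{lem:iso} and Proposition \ref{prop:morphism}
otherwise, the case where $X$ is a point being trivial. The same holds for
its inverse, and the two morphisms are mutually inverse by uniqueness.

It remains to pass from $\pl$ to $\pi$. Let $\varphi:\pi(X)\to\pi(Y)$ be
as in (i) or (ii). Let $g:X\to Y$ induce the same homomorphism on $\pl$,
and set $\psi=\pi(g)$. We show that $\varphi$ and $\psi$ agree in every
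finite quotient $N$ of $\pi(Y)$. After a finite separable extension of
$k$, which preserves our assumptions, the group $\Gamma=N/N^0$ is
constant. Let $\Gamma'\subset\Gamma$ be the image of $\pi(X)$ under
$\varphi$, and let $Y'\to Y$, $X'\to X$ be the pointed Galois covers with
groups $\Gamma$, $\Gamma'$.

By Lemma \ref{lem:cover}, $\varphi$ restricts to a homomorphism
$\pi(X')\to\pi(Y')$, which is an isomorphism in case (i). On $\pl$, it is
induced by a morphism $g':X'\to Y'$, and $g'$ lifts $g$ by Lemma
\ref{lem:faithful}. Thus $\psi$ also maps $\pi(X')$ to $\pi(Y')$, and
\begin{equation}\label{eqn:agree}
\varphi=\psi\quad\text{as homomorphisms }\pi(X')\longrightarrow\pl(Y').
\end{equation}
In particular, $\varphi$ and $\psi$ induce homomorphisms
$\bar\varphi,\bar\psi:\Gamma'\to\Gamma$. We check that these coincide.

Identify $\Gamma$ with the fiber of $Y'$ over $y$. The fiber of
$\pi(Y)\to\Gamma$ over $\delta$ is then the fiber at $\delta$ of the
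universal $\pi(Y')$-torsor over $Y'$. Let $f\in\cO(Y')$ vanish at the base
point. It defines a homomorphism $\pi(Y')\to\alpha_p$, which pushes out
this fiber to the $\alpha_p$-torsor with class $f(\delta)\in k/k^p$. For
$\gamma\in\Gamma'$, the homomorphisms $\varphi$ and $\psi$ map the fiber
of $\pi(X)\to\Gamma'$ over $\gamma$ equivariantly to the fibers over
$\bar\varphi(\gamma)$ and $\bar\psi(\gamma)$. By (\ref{eqn:agree}), it
follows that
\[ f(\bar\varphi(\gamma))-f(\bar\psi(\gamma))\in k^p. \]
If the two points were distinct, we could choose $f$ making this
difference equal to $t$, since $Y'$ is affine. So $\bar\varphi=\bar\psi$.

Therefore, $\gamma\mapsto\varphi(\gamma)\psi(\gamma)^{-1}$ defines a
morphism of schemes $\pi(X)\to N^0$. By (\ref{eqn:agree}), it is invariant
under right multiplication by $\pi(X')$, and hence factors through the
constant scheme $\Gamma'$. As $N^0(k)$ is trivial, so is this morphism.
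This completes the proof of the theorem.

\section{Commutative algebraic groups}
\label{sec:groups}

Let $G$ be a smooth connected commutative algebraic group, with base point
$0$. Recall from \cite[Cor.~2.7, \S 3.2]{Br} the universal profinite
extension
\[ 0\longrightarrow\varpi_1(G)\longrightarrow\widetilde G
\longrightarrow G\longrightarrow0, \]
which identifies $\Hom(\varpi_1(G),N)$ with ${\rm Ext}^1(G,N)$ for any
finite commutative group scheme $N$. Viewed as a pointed torsor, it
defines a homomorphism
\[ h_G:\pi(G)\longrightarrow\varpi_1(G), \]
natural in $G$. This is an epimorphism. Indeed, an extension of $G$ by $N$
which is trivial as a pointed torsor is split, because every pointed
morphism $G\times G\to N$ is zero.

\begin{corollary}\label{cor:groups}
Let $G$, $H$ be smooth connected commutative algebraic groups, where $H$
is affine.
\begin{enumerate}
\item[{\rm (i)}] If $G$ is affine, then the isomorphisms of algebraic
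groups $G\to H$ correspond bijectively to the isomorphisms
$\pi(G)\to\pi(H)$ which map the kernel of $h_G$ into that of $h_H$.
\item[{\rm (ii)}] If $k$ is good, then the same holds for homomorphisms,
and for arbitrary $G$.
\end{enumerate}
\end{corollary}

\begin{proof}
For a morphism of varieties $a:X\to H$, set $[a]=h_H\circ\pi(a)$. Then
$[a+a']=[a]+[a']$, as one sees by using the addition of $\widetilde H$.

We claim that $[a]=0$ implies $a=0$. Over the perfect closure of $k$, the
group $H$ embeds in a product of a torus and of Witt groups (see
\cite[IV.3.1, V.1.2]{DG}). Using a Frobenius twist, we obtain a
homomorphism $H\to T\times W_n^r$ over $k$ with finite kernel, where $T$
is a torus. If $[a]=0$, then the composite morphism $X\to T\times W_n^r$
lifts under the isogeny $p^m\times F^m$ for every $m$. Over $\bar k$, its
coordinates are thus $p^m$th powers for all $m$, and hence constant. This
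proves the claim.

In view of the main theorem, it suffices to show that a morphism of
varieties $g:G\to H$ is a homomorphism whenever
$h_H\circ\pi(g)=\beta\circ h_G$ for some homomorphism $\beta$. Let
$a,a':G\times G\to G$ be the projections. Then
\[ [g\circ(a+a')]=\beta\circ([a]+[a'])=[g\circ a+g\circ a'], \]
and we conclude by the claim.
\end{proof}

\begin{examples}\label{ex:final}
(i) Over any imperfect field, the automorphism groups of $\pi(\bG_a)$ and
$\pi(\bG_m)$ are $k^{\times}$ and $\{\pm1\}$. If $k$ is good, then
$\Hom(\pi(X),\pi(\bG_a))$ is the ideal of $x$ in $\cO(X)$, and the
endomorphisms of $\pi(\bG_m)$ are exactly those induced by the power maps.

\smallskip

\noindent
(ii) The imperfection of $k$ is essential. Over an algebraically closed
field of characteristic $p$, the group of rational points of $\pi(\bG_a)$
is the \'etale fundamental group of the affine line, which is not
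commutative. Conjugation by a noncentral element is a nontrivial
automorphism of $\pi(\bG_a)$ that induces the identity on $\pl(\bG_a)$. It
does not come from a morphism, by Lemma \ref{lem:faithful}, whose proof is
valid over any field of characteristic $p$.

\smallskip

\noindent
(iii) Nor can the affineness of $Y$ be dropped. For a nonzero abelian
variety $G$, we have $\pi(G)=\varpi_1(G)=\varprojlim G[n]$ (see
\cite{No83} and \cite[\S 3.2]{Br}). The uncountable group
$\widehat{\bZ}^{\times}$ acts faithfully on this group scheme, whereas $G$
has only countably many pointed endomorphisms.
\end{examples}

\end{document}
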